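\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cR}{\mathcal{R}}

\newtheorem{Thm}{Theorem}[section]
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Cor}[Thm]{Corollary}
\newtheorem*{Thm*}{Theorem}
\newtheorem*{Question}{Question}
\theoremstyle{definition}
\newtheorem*{Def}{Definition}
\theoremstyle{remark}
\newtheorem{Ex}[Thm]{Example}

\title{Self-Affine Tilings and Meyer Sets in Nilpotent Lie Groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
An expanding automorphism of a simply connected nilpotent Lie group is shown to be the expansion of a self-affine tiling whenever it is the dominant factor of an endomorphism of a lattice. In Euclidean space this proves the conjecture of Kenyon and Solomyak that every Perron matrix is the expansion of a self-affine tiling. The tilings come from the fixed point of a rounding rule on Lipschitz graphs. We also determine, in every simply connected nilpotent Lie group, the expansions of the self-affine tilings that come from approximate lattices.
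\end{abstract}

\section{Introduction}

Yves Meyer's monograph \cite{Meyer} addresses two questions about quasi-crystals: how they are built, and which inflation symmetries they can have. His answer to the first is the cut-and-project construction. After Bj\"orklund and Hartnick introduced approximate lattices \cite{BH}, this answer was extended to nilpotent Lie groups by Machado \cite{Machado} and to semi-simple groups by Hrushovski \cite{Hrushovski}. It now has a counterpart in linear groups over local fields of characteristic zero \cite{MachadoLinear}.

The present article is about the second question. Meyer found that the inflation factors of his sets are the Pisot and Salem numbers. Thurston \cite{Thurston} considered a different class of quasi-crystals, the \emph{self-affine tilings}, in which an expanding linear map sends each tile onto a union of tiles. Their expansions obey a weaker arithmetic constraint. Call an expanding linear map $\varphi$ of $\RR^d$ \emph{Perron} if its eigenvalues are algebraic integers and the following holds: whenever $\lambda'$ is a Galois conjugate of an eigenvalue $\lambda$ and $|\lambda'|\geq|\lambda|$, the map $\varphi$ has at least as many Jordan blocks of each size at $\lambda'$ as at $\lambda$.

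\begin{Thm*}[\cite{Thurston}, \cite{KS}, \cite{Kwapisz}]
The expansion of a self-affine tiling of $\RR^d$ is Perron.
\end{Thm*}

Thurston proved this for similarities of the plane, Kenyon and Solomyak for diagonalisable maps, and Kwapisz in general. The converse is the following problem. Kenyon and Solomyak conjectured a positive answer in the diagonalisable setting of their theorem.

\begin{Question}[\cite{KS}]
Is every Perron map the expansion of a self-affine tiling?
\end{Question}

The answer is yes on the line, by work of Lind \cite{Lind}, and for similarities of the plane, by a theorem of Kenyon \cite{Kenyon}. We know of no general result in higher dimension beyond products of these cases and maps of Pisot type. In nilpotent Lie groups, Beckus, Hartnick and Pogorzelski \cite{BHP} have constructed substitution systems for dilations that preserve a lattice.

We answer the question by proving an existence theorem for all nilpotent Lie groups. From now on $G$ is a simply connected nilpotent Lie group and $\varphi$ is an expanding automorphism of $G$. A \emph{lift} of $\varphi$ is a triple $(F,\psi,\Gamma)$, where $F$ is a simply connected nilpotent Lie group (possibly trivial), $\psi$ is an automorphism of $F$, and $\Gamma$ is a lattice in $G\times F$ which $\varphi\times\psi$ maps into itself.

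\begin{Thm}\label{main}
Suppose that $\varphi$ has a lift $(F,\psi,\Gamma)$ such that every eigenvalue of $\psi$ is strictly smaller in modulus than every eigenvalue of $\varphi$. Then $\varphi$ is the expansion of a self-affine tiling of $G$.
\end{Thm}

The map $\psi$ is allowed to expand, and there is no need to pass to a power of $\varphi$. Both points matter for the first application.

\begin{Cor}\label{perron}
Every Perron map of $\RR^d$ is the expansion of a self-affine tiling. Hence an expanding linear map is the expansion of a self-affine tiling if and only if it is Perron.
\end{Cor}

The second application concerns Carnot groups, which need not contain lattices. If $\mathfrak g=V_1\oplus\dots\oplus V_k$ is a Carnot grading, the dilation by $\lambda$ is the automorphism acting on $V_j$ as $\lambda^j$.

\begin{Cor}\label{carnot}
Let $\lambda>1$ be an algebraic integer whose other conjugates satisfy $|\lambda'|^k<\lambda$. Let $G$ be a Carnot group of step $k$ whose Lie algebra has a homogeneous basis with structure constants in $\QQ(\lambda)$. Then the dilation by $\lambda$ is the expansion of a self-affine tiling of $G$.
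\end{Cor}

Lastly, we find out when the tiling can be taken to be a quasi-crystal in Meyer's sense. Say that a tiling is \emph{Meyer} if the return set of one of its patches lies in an approximate lattice. The next criterion is a nilpotent counterpart of the relation between the Meyer property and Pisot families found by Lee and Solomyak \cite{LS}.

\begin{Thm}\label{meyer}
The automorphism $\varphi$ is the expansion of a Meyer self-affine tiling of $G$ if and only if it has a lift $(F,\psi,\Gamma)$ such that all eigenvalues of $\psi$ have modulus less than $1$.
\end{Thm}

Together, Corollary \ref{carnot} and Theorem \ref{meyer} give self-affine tilings of the Heisenberg group that are not Meyer (Example \ref{heis}). For non-abelian $G$ we do not characterise the expansions of arbitrary self-affine tilings; Theorem \ref{main} is only a sufficient condition.

Here is an outline of the proofs. Following Thurston and Kenyon, we look for the tiling as the shadow of a wrinkled surface in $G\times F$. If $\psi$ expands, the flat surface $G\times\{e\}$ is of no use, because $\varphi\times\psi$ pushes nearby lattice points away from it. However, $\varphi\times\psi$ still reduces the slopes of graphs of maps $G\to F$. We use this gain to pay for a rounding operation. A graph is replaced by a smooth average of nearby points of a $\Gamma$-periodic net, and is then made flat wherever it passes very close to a point of $\Gamma$. The first step leaves only finitely many local shapes. The second creates a pattern that reproduces itself, which gives a repetitive fixed point for $\varphi$ itself.

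The tiles are then obtained by a limiting procedure, close to the one used by Solomyak for pseudo-self-affine tilings \cite{Solomyak}. Corollary \ref{perron} follows by splitting a Perron map into blocks to which Theorem \ref{main} applies. The necessity in Theorem \ref{meyer} rests on Machado's extension of Meyer's theorem.

\section{Definitions}

\subsection{Self-Affine Tilings}

The eigenvalues of an automorphism of a Lie group are those of its differential at $e$. It is \emph{expanding} if they all have modulus greater than $1$. A subset $X\subset G$ is \emph{relatively dense} if $XC=G$ for some compact set $C$.

A \emph{tile} is a non-empty compact subset of $G$ that is the closure of its interior, together with a label. Left translations move the set and keep the label. A \emph{tiling} $\cT$ is a set of tiles that cover $G$ and have pairwise disjoint interiors. A \emph{patch} is a non-empty finite subset $P\subset\cT$, and its \emph{return set} is
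$$R_P:=\{g\in G : gP\subset\cT\}.$$

\begin{Def}
A tiling $\cT$ is \emph{self-affine with expansion $\varphi$} if:
\begin{enumerate}[label=(\roman*)]
\item (finite local complexity) for every compact $C\subset G$, the sets $\{T\in\cT: T\cap gC\neq\emptyset\}$ with $g\in G$ are finite, and there are finitely many of them up to translation;
\item (repetitivity) $R_P$ is relatively dense for every patch $P$;
\item (subdivision) for every $T\in\cT$ the set $\varphi(T)$ is the union of the tiles of a patch $\omega(T)$, and $\omega(gT)=\varphi(g)\omega(T)$ whenever $T$ and $gT$ both belong to $\cT$.
\end{enumerate}
\end{Def}

For $G=\RR^d$ this is the usual notion. In particular, tiles are not required to be connected.

\subsection{Approximate Lattices and Model Sets}

An \emph{approximate lattice} in $G$ is a uniformly discrete and relatively dense set $\Lambda$ such that $e\in\Lambda=\Lambda^{-1}$ and $\Lambda^2$ is covered by finitely many left translates of $\Lambda$. We need two facts about these sets, both in Section \ref{criterion} only.

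\begin{Prop}[Proposition 2.9, \cite{BH}]\label{BH}
A relatively dense set $\Lambda$ with $e\in\Lambda=\Lambda^{-1}$ is an approximate lattice if and only if $\Lambda^3$ has finite intersection with every compact set.
\end{Prop}

For a point $n$ of a product $G\times F$, we write $n=(n_G,n_F)$.

\begin{Thm}[Theorem 1.1, \cite{Machado}]\label{machado}
Let $\Lambda\subset G$ be an approximate lattice. There are a simply connected nilpotent Lie group $F$ and a lattice $\Gamma<G\times F$ such that $\gamma\mapsto\gamma_G$ is an isomorphism from $\Gamma$ to $\langle\Lambda\rangle$, and $\{\gamma_F:\gamma\in\Gamma,\ \gamma_G\in\Lambda\}$ is relatively compact.
\end{Thm}

We also use Malcev's theory of lattices in simply connected nilpotent Lie groups \cite[Chapter II]{Rag}. Such lattices are co-compact, and a homomorphism from one of them to a simply connected nilpotent Lie group extends uniquely to the ambient group.

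\section{Self-Affine Tilings of Nilpotent Lie Groups}

Let $(F,\psi,\Gamma)$ be as in Theorem \ref{main}. Put $N:=G\times F$ and $\Phi:=\varphi\times\psi$.

We may assume that $\Gamma$ projects densely to $F$. To see this, let $L$ be the closure of the projection and $L^0$ its identity component. Then $\psi(L^0)=L^0$. The group $\Gamma$ is co-compact in $G\times L$, and $G\times L^0$ is open in $G\times L$. So $\Gamma\cap(G\times L^0)$ is a lattice in $G\times L^0$ with dense projection to $L^0$, and we replace $F$ by $L^0$.

By the hypothesis on eigenvalues, there are inner products on the Lie algebras of $G$ and $F$ such that
$$\beta:=\|d\varphi^{-1}\|<1\qquad\text{and}\qquad\kappa:=\beta\,\|d\psi\|<1.$$
We give $G$ and $F$ the associated left-invariant Riemannian distances, both written $d$, and we give $N$ their maximum. Closed balls are written $B(x,\rho)$. Fix $c\in(0,1]$ such that distinct points of $\Gamma$ are at distance at least $c$.

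\subsection{Rounding Lipschitz Graphs}

Let $\cS$ be the set of $1$-Lipschitz maps $G\to F$. The group $N$ and the automorphism $\Phi$ act on maps $s:G\to F$ through their graphs:
$$(n\cdot s)(x):=n_F\,s(n_G^{-1}x),\qquad(\Phi s)(x):=\psi\big(s(\varphi^{-1}x)\big).$$
We have $\Phi(n\cdot s)=\Phi(n)\cdot\Phi s$. If $s$ is $L$-Lipschitz, then $\Phi s$ is $\kappa L$-Lipschitz.

Put $\kappa_1:=(1+\kappa)/2$ and $\eta:=(1-\kappa_1)/2$. Let $\delta>0$ be a small parameter and set $\ell:=4\delta/\eta$. We require
\begin{equation}\label{delta}
\ell\leq(1-\beta)c/16\qquad\text{and}\qquad\|d\varphi\|\,\delta\leq1.
\end{equation}
Note that $\delta\leq\ell/16$.

\begin{Def}
An element $\gamma\in\Gamma$ is an \emph{anchor} of a map $t:G\to F$ if $d(\gamma_F,t(\gamma_G))\leq\delta$. It is a \emph{seed} of $t$ if $t$ is constant and equal to $\gamma_F$ on $B(\gamma_G,\delta)$.
\end{Def}

Distinct anchors $\gamma,\gamma'$ of a map in $\cS$ satisfy $d(\gamma_F,\gamma'_F)\leq d(\gamma_G,\gamma'_G)+2\delta$. Hence
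\begin{equation}\label{sep}
d(\gamma_G,\gamma'_G)\geq c-2\delta\geq c/2.
\end{equation}
Our first operation turns anchors into seeds.

\begin{Lem}\label{flatten}
If $\delta$ is small enough, one can attach to every $\kappa_1$-Lipschitz map $t:G\to F$ a map $Kt\in\cS$ such that:
\begin{enumerate}[label=(\roman*)]
\item $K(\gamma\cdot t)=\gamma\cdot Kt$ for $\gamma\in\Gamma$, and $d(Kt(x),t(x))\leq5\delta$ for all $x$;
\item $Kt(x)=t(x)$ unless $x\in B(\gamma_G,\ell)$ for an anchor $\gamma$ of $t$, in which case $Kt(x)$ depends only on $\gamma$, $x$ and $t(x)$;
\item every anchor of $t$ is a seed of $Kt$.
\end{enumerate}
\end{Lem}

\begin{proof}
For $a\geq0$ and $Z$ in the Lie algebra of $F$, put $P_a(Z):=\max(0,1-a/|Z|)\,Z$, with $P_a(0):=0$. This is $1$-Lipschitz in $Z$ and in $a$. By \eqref{delta} and \eqref{sep}, the balls $B(\gamma_G,\ell)$ around anchors are disjoint. On such a ball define
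$$Kt(x):=\gamma_F\exp\Big(P_{a(x)}\big(\log(\gamma_F^{-1}t(x))\big)\Big),\qquad a(x):=4\delta-\eta\,d(\gamma_G,x).$$
Elsewhere put $Kt:=t$. The two definitions agree on the boundary of the ball, where $a=0$.

On the ball, $\gamma_F^{-1}t(x)$ stays within $\delta+\ell$ of $e$. In that region $\exp$ and $\log$ change lengths by a factor $1+o(1)$ as $\delta\to0$. So $Kt$ multiplies the length of curves by at most $\kappa_1+\eta+o(1)$, which is less than $1$ for small $\delta$. Also $d(Kt(x),t(x))\leq(4+o(1))\delta$. Equivariance and (ii) are clear from the formula. Finally, if $x\in B(\gamma_G,\delta)$ then $|\log(\gamma_F^{-1}t(x))|\leq(2+o(1))\delta\leq3\delta\leq a(x)$, which gives (iii).
\end{proof}

We fix $\delta$ from now on. The second operation replaces a map by one that is locally described by a finite amount of data, at almost no cost in slope. It is a mollification by centres of mass, as in \cite{Karcher}. We say that $s$ has \emph{slope at most $L$} on a set if it multiplies the length of curves in that set by at most $L$.

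\begin{Lem}\label{smooth}
Let $\alpha>0$. There are $r\in(0,\alpha]$, $\varepsilon\in(0,r/3]$ and a finite set $E\subset N$ containing $e$ with the following property. For $s\in\cS$ put
$$Y(s):=\{y\in\Gamma E: d(y_F,s(y_G))\leq2\varepsilon\}.$$
Then every point of $G$ is within $\varepsilon$ of $y_G$ for some $y\in Y(s)$. Moreover, one can attach to every $s\in\cS$ a smooth map $Ss:G\to F$ such that:
\begin{enumerate}[label=(\roman*)]
\item $S(\gamma\cdot s)=\gamma\cdot Ss$ for $\gamma\in\Gamma$, and $d(Ss(x),s(x))\leq\alpha$ for all $x$;
\item $Ss(x)$ depends only on $x$ and the set $\{y\in Y(s):y_G\in B(x,2r)\}$;
\item if $s$ has slope at most $L\leq1$ on $B(x,2r)$, then the differential of $Ss$ at $x$ has norm at most $L+\alpha$.
\end{enumerate}
\end{Lem}

\begin{proof}
Every compactly supported probability measure $\nu$ on $F$ has a unique \emph{barycentre}, that is, a point $b\in F$ with
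$$\int\log(b^{-1}f)\,d\nu(f)=0.$$
Indeed, solve this equation modulo the centre by induction. Multiplying $b$ by a central element $\exp Z$ then subtracts $Z$ from the integral. The induction also shows that $\log b$ is a polynomial without constant term in finitely many moments of $\log_*\nu$ of positive degree. The barycentre commutes with left translations. Consequently, if $\nu$ is supported in $B(f_0,\rho)$ with $\rho\leq1$, then $d(b,f_0)=O(\rho)$. Implied constants in this proof depend only on the metric groups $G$ and $F$.

Let $r$ be small and $\varepsilon\leq r/3$. As $\Gamma$ is co-compact, we can choose $E$ so that every point of $N$ is within $\varepsilon$ of $\Gamma E$. A point $y\in\Gamma E$ within $\varepsilon$ of $(w,s(w))$ belongs to $Y(s)$. So for every $w\in G$ the finite set $\{y\in Y(s):d(y_G,w)\leq\varepsilon\}$ is non-empty. Let $\nu_w$ be the image under $y\mapsto y_F$ of the uniform probability measure on this set. It is supported in $B(s(w),3\varepsilon)$.

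Fix a smooth probability density $\theta$ on $G$, depending only on $r$ and supported in $B(e,r)$. Define $Ss(x)$ as the barycentre of
$$\int_G\nu_w\,\theta(x^{-1}w)\,dw.$$
The moments of this measure are smooth in $x$, so $Ss$ is smooth. The measure is supported in $B(s(x),2r)$, so $d(Ss(x),s(x))=O(r)$. This gives (i) for small $r$, and (ii) holds by construction.

For (iii), translate $s$ and the family $(\nu_w)$ by an element of $N$ so that $x=e$ and $Ss(e)=e$. All points of $F$ that occur below are then within $O(r)$ of $e$. Let $X$ be a unit vector in the Lie algebra of $G$ and put $b(u):=Ss(\exp uX)$. Differentiate the identity
$$\int_G\int_F\log(b(u)^{-1}f)\,d\nu_w(f)\;\theta(\exp(-uX)w)\,dw=0$$
at $u=0$. Writing $\dot\theta(w):=\frac{d}{du}\big|_{u=0}\theta(\exp(-uX)w)$, we get
$$(\mathrm{Id}+O(r))\,b'(0)=\int_G\Big(\int_F\log f\,d\nu_w(f)\Big)\dot\theta(w)\,dw=\int_G\log s(w)\,\dot\theta(w)\,dw+O\big(\varepsilon\|\dot\theta\|_1\big).$$
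The last integral is the derivative at $u=0$ of $\int\log s(\exp(uX)w)\,\theta(w)\,dw$. For $w\in B(e,r)$, the curve $u\mapsto\exp(uX)w$ has speed $|\mathrm{Ad}(w^{-1})X|=1+O(r)$. Therefore
$$|b'(0)|\leq L+O(r)+O\big(\varepsilon\|\dot\theta\|_1\big).$$
Since $\|\dot\theta\|_1$ is bounded in terms of $r$, it suffices to choose first $r$ and then $\varepsilon$ small enough.
\end{proof}

It remains to choose $\alpha$. As $\Gamma$ projects densely to $F$, the $\Gamma$-invariant open sets
$$\{(x,f)\in N: d(\gamma_G,x)<M\text{ and }d(\gamma_F,f)<\delta/2\text{ for some }\gamma\in\Gamma\}$$
increase to $N$ as $M\to\infty$. By co-compactness, one of them is all of $N$. Fix such an $M$, and apply Lemma \ref{smooth} with $\alpha$ so small that
\begin{equation}\label{alpha}
\kappa(1+\alpha)\leq\kappa_1,\qquad\|d\psi\|\,\alpha\leq\delta,\qquad\alpha\leq\frac{(1-\beta)\delta}{4},\qquad\alpha\leq\frac{(1-\kappa)\delta}{4M}.
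\end{equation}
For $s\in\cS$ the map $\Phi Ss$ is then $\kappa_1$-Lipschitz. So we may define
$$\cR:\cS\to\cS,\qquad\cR s:=K(\Phi Ss).$$
The two lemmas give the following properties.
\begin{enumerate}[label=(R\arabic*)]
\item $\cR(\gamma\cdot s)=\Phi(\gamma)\cdot\cR s$ for all $\gamma\in\Gamma$.
\item $\cR s(x)$ depends only on $x$ and the points $y\in Y(s)$ with $y_G\in B(\varphi^{-1}x,1)$. In particular, it depends only on the restriction of $s$ to that ball.
\item $d(\cR s(x),\Phi s(x))\leq6\delta$ for all $x$.
\item If $\gamma$ is a seed of $s$, then $\Phi(\gamma)$ is an anchor of $\Phi Ss$, hence a seed of $\cR s$.
\end{enumerate}

\subsection{A Repetitive Fixed Point}

Given $s\in\cS$, say that $\gamma\in\Gamma$ \emph{matches $z$ with $z'$ to radius $\rho$} if $z'=\gamma_Gz$ and $\gamma\cdot s=s$ on $B(z',\rho)$. We write $z\sim_\rho z'$ when such a $\gamma$ exists. This is an equivalence relation on $G$.

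\begin{Prop}\label{fixed}
There is $s\in\cS$ with $\cR s=s$ such that:
\begin{enumerate}[label=(\roman*)]
\item for every $\rho$ there is $n$ such that, for every seed $\gamma$ of $s$, the element $\Phi^n(\gamma)$ matches $e$ with $\varphi^n(\gamma_G)$ to radius $\rho$;
\item the set $\{\gamma_G:\gamma\text{ is a seed of }s\}$ is relatively dense;
\item for every $\rho$, the set $D:=\{y_G:y\in Y(s)\}$ meets only finitely many classes of $\sim_\rho$.
\end{enumerate}
\end{Prop}

\begin{proof}
\emph{Existence and (i).} Suppose that $e$ is a seed of both $s_1,s_2\in\cS$, and that $s_1=s_2$ on $B(e,\rho)$ for some $\rho\geq\delta$. Put $t_i:=\Phi Ss_i$ and $\mu:=(1+\beta)/(2\beta)>1$. By \eqref{alpha} we have $(\rho-2r)/\beta\geq\mu\rho$, so $t_1=t_2$ on $B(e,\mu\rho)$. By Lemma \ref{flatten}(ii), $\cR s_1=\cR s_2$ on $B(e,\mu\rho-\ell)$. When $\rho\geq c/4$, this radius is at least $\frac{1+\mu}{2}\rho$ by \eqref{delta}.

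For smaller $\rho$, note that $e$ is an anchor of $t_1$ and $t_2$ by (R4). By \eqref{sep}, no other anchor affects $B(e,c/4)$. Hence $\cR s_1=\cR s_2$ on $B(e,\min(\mu\rho,c/4))$.

Starting from $\rho=\delta$ and iterating, we obtain radii $\rho_n\to\infty$ such that
\begin{equation}\label{forget}
\cR^ns_1=\cR^ns_2\text{ on }B(e,\rho_n)\quad\text{whenever $e$ is a seed of $s_1$ and of $s_2$.}
\end{equation}
Take for $s_1$ the constant map $e$ and $s_2:=\cR s_1$. Then the sequence $\cR^ns_1$ is eventually constant on every ball. Its limit $s\in\cS$ has $e$ as a seed, and $\cR s=s$ by (R2).

If $\gamma$ is a seed of $s$, then $e$ is a seed of $\gamma^{-1}\cdot s$. By (R1) and \eqref{forget}, $\Phi^n(\gamma)^{-1}\cdot s=s$ on $B(e,\rho_n)$. This proves (i).

\emph{Proof of (ii).} The idea is that in the absence of seeds the graph becomes so flat that it must meet an anchor. Put $\rho:=\max(M,1/(1-\beta))$ and choose $n\geq1$ with $\kappa^n\leq\delta/(4M)$. Let $x\in G$ and $B_k:=B(\varphi^{-k}x,\rho)$. Suppose that no seed $\gamma$ of $s$ satisfies $d(\gamma_G,\varphi^{-k}x)\leq\rho+1$ for any $0\leq k<n$.

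Anchors of $t:=\Phi Ss$ are seeds of $Kt=s$. So $s=t$ on $B_k$ for $0\leq k<n$. The $2r$-neighbourhood of $\varphi^{-1}(B_k)$ lies in $B_{k+1}$. By Lemma \ref{smooth}(iii), if $s$ has slope at most $L\leq1$ on $B_{k+1}$, then it has slope at most $\kappa(L+\alpha)$ on $B_k$. Since $s$ has slope at most $1$ on $B_n$, its slope on $B_0$ is at most
$$\kappa^n+\frac{\alpha}{1-\kappa}\leq\frac{\delta}{2M}.$$
By the choice of $M$, some $\gamma\in\Gamma$ satisfies $d(\gamma_G,x)<M$ and $d(\gamma_F,s(x))<\delta/2$. Then $d(\gamma_F,t(\gamma_G))=d(\gamma_F,s(\gamma_G))\leq\delta$. So $\gamma$ is an anchor of $t$ and a seed of $s$, a contradiction.

Thus there are $k<n$ and a seed $\gamma$ with $d(\gamma_G,\varphi^{-k}x)\leq\rho+1$. By (R4), $\Phi^k(\gamma)$ is a seed, and its $G$-component is within $\|d\varphi\|^n(\rho+1)$ of $x$. This bound does not depend on $x$.

\emph{Proof of (iii).} The lattice $\Phi(\Gamma)$ has finite index in $\Gamma$, so $\Gamma E=\Phi(\Gamma)E'$ for a finite set $E'$. Let $y\in Y(s)$. Write $y=\Phi(\gamma)u$ with $\gamma\in\Gamma$ and $u\in E'$, and put $s':=\gamma^{-1}\cdot s$. Then $\cR s'=\Phi(\gamma)^{-1}\cdot s$, so $\cR s'(u_G)$ is within $2\varepsilon$ of $u_F$.

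By (R3), $s'(\varphi^{-1}u_G)$ lies in a compact set independent of $y$. As $s'$ is $1$-Lipschitz, the part of $Y(s')$ above any fixed ball is contained in a finite subset of $\Gamma E$ independent of $y$. By (R2), there are only finitely many possibilities for $u$ and for the restriction of $\Phi(\gamma)^{-1}\cdot s$ to $B(u_G,\rho)$. If $y=\Phi(\gamma)u$ and $y'=\Phi(\gamma')u$ give the same restriction, then $\Phi(\gamma'\gamma^{-1})$ matches $y_G$ with $y'_G$ to radius $\rho$.
\end{proof}

\subsection{Proof of Theorem \ref{main}}\label{tiles}

Let $s$ and $D$ be given by Proposition \ref{fixed}. The set $D$ meets every ball in a finite set and every ball of radius $\varepsilon$ in a non-empty set. It contains the $G$-components of the seeds, and these are at least $c$ apart because $s$ is $1$-Lipschitz.

Fix a total order on the set $G$ and define $q:G\to D$ as follows. If $x\in B(\gamma_G,\delta)$ for a seed $\gamma$, put $q(x):=\gamma_G$. Otherwise let $q(x)$ be the point $z\in D\cap B(x,\varepsilon)$ for which $x^{-1}z$ is least. Then $d(q(x),x)\leq\delta$. The rule is local, in the sense that for $\gamma\in\Gamma$,
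\begin{equation}\label{qlocal}
q(\gamma_Gx)=\gamma_Gq(x)\quad\text{whenever }\gamma\cdot s=s\text{ on }B(\gamma_Gx,2\delta).
\end{equation}
For $w\in D$ put $p(w):=q(\varphi^{-1}w)$, and call $w$ a \emph{child} of $p(w)$. By \eqref{delta}, the children of $z$ lie in $B(\varphi z,1)$.

\begin{proof}[Proof of Theorem \ref{main}]
\emph{Step 1: a cover by compact sets.} Consider the sequences $(z_n)_{n\geq0}$ in $D$ with $p(z_{n+1})=z_n$. They satisfy $d(\varphi^{-n-1}z_{n+1},\varphi^{-n}z_n)\leq\beta^n\delta$, so $\varphi^{-n}z_n$ converges. Let $A(z)$ be the set of limits obtained with $z_0=z$.

The set $A(z)$, which may be empty, is a continuous image of the space of rays in a locally finite tree. So it is compact. It lies in $B(z,1)$ because $\delta/(1-\beta)\leq1$. By definition,
\begin{equation}\label{subdiv}
\varphi(A(z))=\bigcup_{p(w)=z}A(w).
\end{equation}
These sets cover $G$. Indeed, for $x\in G$ and $j\leq n$, the point $p^{n-j}(q(\varphi^nx))$ belongs to the finite set $D\cap B(\varphi^jx,1)$. A diagonal extraction gives a sequence $(z_j)$ as above with $d(z_j,\varphi^jx)\leq1$, and then $x\in A(z_0)$.

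\emph{Step 2: the overlaps are nowhere dense.} Let $\gamma$ be a seed, $w\in D$ and $a:=d(w,\varphi\gamma_G)$. We claim that
\begin{equation}\label{contract}
d(p(w),\gamma_G)\leq\tfrac{1+\beta}{2}\,a,\qquad\text{and}\qquad p(w)=\gamma_G\ \text{ if }a\leq\delta.
\end{equation}
If $d(\varphi^{-1}w,\gamma_G)\leq\delta$, then $p(w)=\gamma_G$. Otherwise $a>\delta$. In that case $q$ moves $\varphi^{-1}w$ either by at most $\varepsilon$, or by at most $\delta$ to another seed, which forces $a\geq c-\delta$. By \eqref{delta} and \eqref{alpha}, it moves it by at most $(1-\beta)a/2$ in both cases. As $d(\varphi^{-1}w,\gamma_G)\leq\beta a$, the claim follows.

All the $\Phi^j(\gamma)$ are seeds. So \eqref{contract} shows that, for large $n$, every $w\in D\cap B(\varphi^n\gamma_G,1)$ satisfies $p^n(w)=\gamma_G$. By \eqref{subdiv}, the point $\gamma_G$ therefore lies in $A(z)$ only for $z=\gamma_G$.

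Now put
$$U(z):=G\setminus\bigcup_{w\in D\setminus\{z\}}A(w).$$
These sets are open and pairwise disjoint, and $U(z)\subset A(z)$. By \eqref{subdiv},
\begin{equation}\label{parent}
\varphi^{-1}(U(w))\subset U(p(w)).
\end{equation}
Their union $O$ thus contains $\varphi^{-n}(\gamma_G)$ for every seed $\gamma$ and every $n\geq0$. By Proposition \ref{fixed}(ii), $O$ is dense.

Let $T(z)$ be the closure of $U(z)$. The non-empty sets $T(z)$ are compact, are the closures of their interiors, and have disjoint interiors. They form a locally finite family whose union contains $O$, so they cover $G$. By \eqref{parent}, the set $O\cap\varphi(U(z))$ is the union of the $U(w)$ over the children $w$ of $z$. It is dense in $\varphi(U(z))$, and hence
\begin{equation}\label{subdivT}
\varphi(T(z))=\bigcup_{p(w)=z}T(w).
\end{equation}

\emph{Step 3: labels.} Put $\rho_*:=2/(1-\beta)$. Suppose that $\gamma$ matches $z\in D$ with $z'\in D$ to a radius $\rho\geq\rho_*$. By (R1) and (R2), $\Phi(\gamma)\cdot s=s$ on the ball of radius $(\rho-1)/\beta\geq\rho+1$ around $\varphi z'$. Together with \eqref{qlocal}, this gives:
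\begin{itemize}
\item[$(*)$] $w\mapsto\varphi(\gamma_G)w$ is a bijection from the children of $z$ to those of $z'$, and $\Phi(\gamma)$ matches each child with its image to radius $\rho$.
\end{itemize}
Iterating $(*)$ yields $A(z')=\gamma_GA(z)$. The set $U(z)$ is determined by the sets $A(w)$ with $w\in D\cap B(z,2)$. So $T(z')=\gamma_GT(z)$ as soon as $\rho\geq\rho_*+2$.

Label each non-empty $T(z)$ by the class of $z$ for $\sim_{\rho_*+2}$, and let $\cT$ be the resulting tiling. A non-empty compact subset of $G$ is preserved by no non-trivial left translation, since $G$ has no non-trivial compact subgroup. Hence:
\begin{itemize}
\item[$(**)$] two labelled tiles satisfy $T(z')=gT(z)$ if and only if $g=\gamma_G$ for some $\gamma\in\Gamma$ matching $z$ with $z'$ to radius $\rho_*+2$.
\end{itemize}

\emph{Step 4: the three axioms.} Subdivision follows from \eqref{subdivT}, $(*)$ and $(**)$. For $z\in D$ and $\rho>0$, let $P(z,\rho)$ be the set of tiles $T(w)$ with $w\in B(z,\rho)$. If $\gamma$ matches $z$ with $z'$ to radius $\rho+\rho_*+2$, then $\gamma_GP(z,\rho)=P(z',\rho)$.

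The tiles meeting $B(x,\rho)$ all belong to $P(q(x),\rho+2)$. So Proposition \ref{fixed}(iii) gives finite local complexity. Any patch lies in some $P(e,\rho)$. By Proposition \ref{fixed}(i), there is $n$ such that its return set contains $\varphi^n(\gamma_G)$ for every seed $\gamma$. This set is relatively dense by Proposition \ref{fixed}(ii), which gives repetitivity.
\end{proof}

\subsection{From Theorem \ref{main} to Corollaries \ref{perron} and \ref{carnot}}

\begin{proof}[Proof of Corollary \ref{perron}]
Let $f\in\ZZ[X]$ be monic and irreducible, let $k\geq1$, and let $t>1$ be the modulus of a root of $f$. The companion matrix of $f^k$ acts on $\RR^m$, where $m=k\deg f$. It is invertible and maps $\ZZ^m$ into itself. It has exactly one Jordan block, of size $k$, at each root of $f$.

Write $\RR^m=G\oplus F$, where $G$ comes from the generalised eigenspaces of the roots of modulus at least $t$, and $F$ from the other roots. Let $\varphi_{f,k,t}$ and $\psi$ be the restrictions of the companion matrix to $G$ and $F$. Then $(F,\psi,\ZZ^m)$ is a lift satisfying the hypothesis of Theorem \ref{main}. So $\varphi_{f,k,t}$ is the expansion of a self-affine tiling.

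Now let $\varphi$ be Perron, and let $m_k(\lambda)$ be its number of Jordan blocks of size $k$ at $\lambda$. Let $f$ be the minimal polynomial of an eigenvalue, and let $j,k\geq1$. By the Perron condition, the set of roots $\lambda$ of $f$ with $m_k(\lambda)\geq j$ is either empty or the set of all roots of modulus at least $t$, where $t>1$ is the smallest modulus in it.

Form the direct sum of the corresponding maps $\varphi_{f,k,t}$ over all $(f,k,j)$. It has the same Jordan form as $\varphi$, so it is conjugate to $\varphi$ over $\RR$. The product of self-affine tilings, with tuples of labels as labels, is self-affine for the direct sum of their expansions. This proves the first assertion. The second follows from the theorem of \cite{KS,Kwapisz} quoted in the introduction.
\end{proof}

\begin{proof}[Proof of Corollary \ref{carnot}]
Let $\mathcal O$ be the ring of integers of $\QQ(\lambda)$. Multiply the given basis by a sufficiently divisible integer. Its $\mathcal O$-span $\mathfrak l$ is then closed under brackets and under the Baker--Campbell--Hausdorff product. It is stable under the dilation by $\lambda$.

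We have $\mathfrak l\otimes_\ZZ\RR=\mathfrak g\times\mathfrak f$, where $\mathfrak f$ is the product of the conjugate Lie algebras at the other archimedean places of $\QQ(\lambda)$. So $\exp\mathfrak l$ is a lattice in the corresponding group $G\times F$, and we obtain a lift. The eigenvalues of $\psi$ are the numbers $\lambda'^j$ with $\lambda'\neq\lambda$ conjugate to $\lambda$ and $1\leq j\leq k$. They have modulus less than $\lambda$, so Theorem \ref{main} applies.
\end{proof}

\section{Criterion for the Meyer Property}\label{criterion}

\begin{proof}[Proof of Theorem \ref{meyer}, sufficiency]
Run the construction of Section 3 with an inner product for which $\|d\psi\|<1$. By (R3), the fixed point satisfies
$$d(s(x),e)\leq\|d\psi\|\,d(s(\varphi^{-1}x),e)+6\delta.$$
Since $\varphi^{-n}x\to e$, iterating this shows that $s$ is bounded.

Let $P=\{T(z)\}$ be a patch with one tile, and let $g\in R_P$. By $(**)$, there is $\gamma\in\Gamma$ with $g=\gamma_G$ and $\gamma_Fs(z)=s(gz)$. So there is a compact symmetric set $W\subset F$ containing $e$ such that
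$$R_P\subset\Lambda:=\{\gamma_G:\gamma\in\Gamma,\ \gamma_F\in W\}.$$
The set $\Lambda$ is symmetric, contains $e$, and is relatively dense because $R_P$ is. Since $\Gamma$ is discrete and $W^3$ is compact, $\Lambda^3$ meets compact sets in finite sets. By Proposition \ref{BH}, $\Lambda$ is an approximate lattice.
\end{proof}

\begin{proof}[Proof of Theorem \ref{meyer}, necessity]
Let $\cT$ be a Meyer self-affine tiling with expansion $\varphi$. Let $P_0$ be the patch of tiles containing $e$, and put $R:=R_{P_0}$. Extend $\omega$ to patches by taking unions.

Every tile belongs to $\omega(T)$ for some tile $T$. Since $\varphi$ fixes $e$, this gives $P_0\subset\omega(P_0)$. The patch $P_0$ covers a neighbourhood of $e$, so any given patch lies in $\omega^n(P_0)$ for all large $n$. Moreover $\varphi^n(h)\,\omega^n(P_0)\subset\cT$ for all $h\in R$. We deduce:
\begin{enumerate}[label=(\alph*)]
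\item $\varphi(R)\subset R$;
\item for every patch $P$, we have $\varphi^n(R)\subset R_P$ for all large $n$;
\item for $g,h\in R$, we have $\varphi^n(h)g\in R$ for all large $n$.
\end{enumerate}
By (b), the set $R$ lies in the image of an approximate lattice under some $\varphi^{-n}$. So $\Lambda:=R\cup R^{-1}$ is an approximate lattice by Proposition \ref{BH}.

Let $F$ and $\Gamma$ be given by Theorem \ref{machado}, and define $\tau:\langle\Lambda\rangle\to F$ by $\tau(\gamma_G):=\gamma_F$. It is bounded on $\Lambda$. By (a), $\varphi$ induces an injective endomorphism of $\Gamma$. This extends to an endomorphism $\Phi$ of $G\times F$. The image of $\Phi$ contains a discrete subgroup of Hirsch length $\dim(G\times F)$, so $\Phi$ is an automorphism. By uniqueness of extensions it lies above $\varphi$. Thus
$$\Phi(g,f)=(\varphi(g),\chi_0(g)\psi(f))$$
for an automorphism $\psi$ of $F$ and a homomorphism $\chi_0:G\to F$. For $g\in\Lambda$ we have $\chi_0(g)=\tau(\varphi g)\,\psi(\tau g)^{-1}$. So $\chi_0$ is bounded on a relatively dense set, hence on $G$, and is therefore trivial. This shows that $(F,\psi,\Gamma)$ is a lift of $\varphi$.

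Suppose that $\psi$ has an eigenvalue of modulus at least $1$. Its eigenvalues are products of eigenvalues on $F/[F,F]$. So there are $\zeta\in\CC$ with $|\zeta|\geq1$ and a non-zero continuous homomorphism $\chi:F\to(\CC,+)$ with $\chi\circ\psi=\zeta\chi$. As $\Gamma$ is a lattice, $\chi\circ\tau$ is non-zero. Since $R$ generates $\langle\Lambda\rangle$, we may rescale $\chi$ so that $\chi(\tau h)=1$ for some $h\in R$.

There are arbitrarily large $n$ with $\operatorname{Re}\zeta^n\geq1/2$. By (c), we can define $g_0:=e$ and $g_{j+1}:=\varphi^{n_j}(h)g_j\in R$ using such exponents $n_j$. Then
$$\operatorname{Re}\chi(\tau g_j)=\sum_{i<j}\operatorname{Re}\zeta^{n_i}\geq j/2.$$
This contradicts the boundedness of $\tau$ on $R$.
\end{proof}

\begin{Ex}\label{heis}
Let $G$ be the three-dimensional Heisenberg group and $\lambda=(1+\sqrt{13})/2$. The conjugate $\lambda'=(1-\sqrt{13})/2$ satisfies $1<\lambda'^2<\lambda$. By Corollary \ref{carnot}, the dilation by $\lambda$ is the expansion of a self-affine tiling of $G$. In any lift, the characteristic polynomial of $\varphi\times\psi$ has rational coefficients, so $\lambda'$ is an eigenvalue of $\psi$. By Theorem \ref{meyer}, no self-affine tiling with this expansion is Meyer.

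We do not know which Perron numbers having a conjugate with $\sqrt\lambda\leq|\lambda'|<\lambda$ occur as dilation factors of self-affine tilings of the Heisenberg group.
\end{Ex}

\end{document}
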